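\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\title[Abelian $p$-subgroups of Cremona groups]{Abelian $p$-subgroups of
  Cremona groups over non-closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}
\newcommand{\ve}{\varepsilon}

\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
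\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
  We prove that a finite abelian $2$-group $\prod_i \Z/d_i\Z$ embeds
  in the Cremona group $\Cr_n(\Q)$ if and only if
  $\sum_i d_i \leq 4n$. This is deduced from a sharp lower bound,
  depending on the roots of unity in the base field, for the dimension
  of a rationally connected variety on which a given abelian $p$-group
  acts faithfully. We also bound the order of an arbitrary finite
  $p$-subgroup of $\Cr_n(\Q)$ by $p^{O(n \log n)}$, towards a question
  of Serre.
\end{abstract}

\maketitle

\section{Introduction} \label{s:intro}

Let $k$ be a field of characteristic zero and $X$ a variety over
$k$. We write $\Bir(X)$ for the group of $k$-automorphisms of the
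function field of $X$; for $X = \bP^n$ this is the \emph{Cremona
  group} $\Cr_n(k)$. If $k$ contains few roots of unity, the finite
subgroups of $\Cr_n(k)$ are subject to restrictions which disappear
over the algebraic closure. The model for these is Minkowski's bound
for the finite $p$-subgroups of $\GL_n(\Q)$, for which we refer to
\cite{serre-bounds}. In particular, $\GL_n(\Q)$ has an element of order
$p^s > 1$ exactly when $(p-1)p^{s-1} \leq n$.

In \cite{serre-cremona}, Serre proved the analogue of Minkowski's
bound for $\Cr_2(k)$ and asked what happens in higher rank. By work of
Prokhorov--Shramov \cite{ps} and Birkar \cite{birkar} the finite
subgroups of $\Cr_n(\Q)$ have bounded order, but their argument does
not give an explicit bound; one was found for $n = 3$ by Zaitsev
\cite{zaitsev}. For arbitrary $n$, Koll\'ar and Zhuang
\cite[Corollary 11]{kz} showed that an abelian $p$-subgroup of
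$\Cr_n(\C)$ has rank at most $pn/(p-1)$. The best bound that we know
of for the orders of elements is due to Haution \cite{haution-ed}: if
$\Cr_n(\Q)$ has an element of order $p^s$ then
\begin{equation} \label{e:haution}
  p^{s-1} \leq n \cdot p^{\lf n/(p-1) \rf} .
\end{equation}
This is exponential in $n$, while linear groups only provide elements
of $p$-power order linear in $n$. Our purpose here is to close this gap,
and to find the exact form of Minkowski's bound for abelian $p$-groups
acting on rationally connected varieties over a large class of fields
(Theorems \ref{t:main} and \ref{t:converse}).

For $p=2$ and $k = \Q$ our results give the following classification
(Corollary \ref{c:cyclo}).

\begin{thm} \label{t:Q}
  Let $d_1, \dots, d_r > 1$ be powers of $2$. The group
  $\prod_i \Z/d_i\Z$ embeds in $\Cr_n(\Q)$ if and only if
  $d_1 + \dots + d_r \leq 4n$. In particular, $\Cr_n(\Q)$ has an
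  element of order $2^s$ if and only if $2^s \leq 4n$.
\end{thm}

We obtain such a classification over every formally real field. For an
arbitrary prime we have the following (Corollaries \ref{c:cyclo} and
\ref{c:minkowski}).

\begin{thm} \label{t:p}
  Let $p$ be a prime, $n \geq 1$ and $N = \lf pn/(p-1) \rf$.
  \begin{enumerate}
  \item Let $d_1, \dots, d_r > 1$ be powers of $p$. The group
    $\prod_i \Z/d_i\Z$ acts faithfully on some rationally connected
    variety of dimension $n$ over $\Q(\zeta_p)$ if and only if
    $d_1 + \dots + d_r \leq pN$.
  \item Any finite $p$-group acting faithfully on such a variety has
    order at most $p^{2N \log_2(2N)}$.
  \end{enumerate}
\end{thm}

Thus \eqref{e:haution} can be replaced by $(p-1)p^{s-2} \leq n$: the
largest $p$-power order of an element of $\Cr_n(\Q)$ is at most $p$
times the corresponding number for $\GL_n(\Q)$. For fixed $p$, the
exponent in (2) is optimal up to a factor $O(\log n)$. We do not
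determine the exact maximum for nonabelian groups.

The earlier bounds of Xu \cite{xu}, Koll\'ar--Zhuang and Haution come
from Chern numbers, by way of fixed point theorems
\cite{haution-fixed} or essential dimension. A smooth projective
rationally connected variety has $\chi(X,\cO_X) = 1$, and passing from
this to a Chern number costs the factor $p^{\lf n/(p-1) \rf}$ in the
denominator of the Todd polynomial. This is the factor which appears in
\eqref{e:haution}. We also use no property of $X$ other than its Euler
characteristic, but we work with this number directly. If $G$ is
abelian, $\chi(X,\cO_X)$ is a sum, indexed by the characters of $G$, of
Euler characteristics of line bundles on a model of $X/G$. We show that
the sum is divisible by $p$ when $\dim(X)$ is too small.

Two facts about group algebras in characteristic $p$ are responsible
for this, and they are the subject of \S\ref{s:euler}. The first is
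that, for a power $q$ of $p$, the algebra $\F_p[\Z/q\Z]$ is the
coordinate ring of the infinitesimal group scheme $\mu_q$, and the sum
of the group elements vanishes to order $q-1$ at the origin. This leads
to a congruence of Chevalley--Warning type (Proposition
\ref{p:vanish}). The second is that the Brauer homomorphism allows us
to treat a Galois orbit of $b$ divisors as though it had codimension
$b$ (Lemma \ref{l:brauer}). In \S\ref{s:eigen} we show that characters
of large order give rise to line bundles which have large codimension
in this sense. For $p=2$ and $k = \Q$ the natural argument, which uses
norms, breaks down, and we have to apply the Brauer homomorphism twice
(Lemma \ref{l:real}). In \S\ref{s:main} we prove the lower bound on the
dimension and construct varieties which attain it, and in
\S\ref{s:cremona} we deduce the statements above.

\subsection{Notation} \label{s:notation}

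All fields other than $\F_p$ have characteristic zero and all varieties
are geometrically integral. A variety is \emph{rationally connected} if
a smooth projective model of it is rationally connected over the
algebraic closure. Finite groups always act by automorphisms defined
over the base field.

We fix a prime $p$ and write $\zeta_d$ for a primitive $d$-th root of
unity. For a power $d$ of $p$ we set $w_k(d) = [k(\zeta_d):k]$ and
$q_k(d) = |\mu_d(k)|$. For an abelian $p$-group
$G \cong \prod_{i=1}^r \Z/d_i\Z$, with all $d_i > 1$, we set
\[
  c_k(G) = \sum_{i=1}^r w_k(d_i) \Big(1 - \frac{1}{q_k(d_i)}\Big) .
\]
We will consider fields $k$ satisfying one of the following conditions.
\begin{enumerate}
\item[(I)] Either $p$ is odd and $\zeta_p \in k$, or $p=2$ and
  $\zeta_4 \in k$.
\item[(II)] $p=2$ and some element of $\Gal(\bar{k}/k)$ inverts all
  roots of unity of $2$-power order.
\end{enumerate}
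Condition (II) holds for every formally real field, and it implies that
$q_k(d) = 2$ for $d > 1$. Under (I), the group $\Gal(k(\zeta_d)/k)$
lies in the cyclic group of units which are $1$ modulo $p$ (modulo $4$
if $p=2$), so
\begin{equation} \label{e:gal}
  \Gal(k(\zeta_d)/k) = \{ u \in (\Z/d\Z)^{\times} : u \equiv 1 \bmod
  q_k(d) \}, \qquad d = w_k(d)\, q_k(d) .
\end{equation}

\section{Euler characteristics modulo \texorpdfstring{$p$}{p}}
\label{s:euler}

\subsection{Filtrations on group algebras}

Let $P$ be an abelian group, written additively, and let
$\chi: P \to \F_p$ be any function. We write $e^x$ for the basis
element of $\F_p[P]$ corresponding to $x \in P$ and extend $\chi$
linearly to $\F_p[P]$. By an \emph{$n$-filtration} of $(P,\chi)$ we
mean a chain of ideals $\F_p[P] = J_0 \supset J_1 \supset \cdots$ such
that
\[
  J_i J_j \subset J_{i+j}, \qquad e^x - 1 \in J_1 \text{ for all } x
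  \in P, \qquad \chi(J_{n+1}) = 0 .
\]
Given an $n$-filtration, we set $P_j = \{x \in P : e^x - 1 \in
J_j\}$. These sets form a decreasing chain of subgroups with $P_1 =
P$. Since $e^{px} - 1 = (e^x-1)^p$, we have
\begin{equation} \label{e:p}
  p P_j \subset P_{pj} .
\end{equation}

\begin{ex} \label{e:snapper}
  Let $P$ be the Picard group of a projective variety of dimension $n$
  and let $\chi$ be the Euler characteristic modulo $p$. By Snapper's
  theorem \cite[Chapter I, \S1]{kleiman}, the Euler characteristic of
  $m_1x_1 + \dots + m_sx_s$ is a polynomial of total degree at most $n$
  in the integers $m_i$. Its differences of order $n+1$ vanish, so
  $\chi$ kills every element $e^{x_0}\prod_{i=1}^{n+1}(e^{x_i}-1)$. Thus
  the powers of the augmentation ideal form an $n$-filtration.
\end{ex}

The next lemma is the means by which Galois groups enter our
bounds. The map $\beta$ in it is the Brauer homomorphism of modular
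representation theory.

\begin{lem} \label{l:brauer}
  Let $\Delta$ be a finite $p$-group acting on $P$ and preserving
  $\chi$ as well as an $n$-filtration $(J_j)$. Define
  \[
    \beta: \F_p[P]^{\Delta} \to \F_p[P^{\Delta}], \qquad \sum_{x \in P}
    a_x e^x \mapsto \sum_{x \in P^{\Delta}} a_x e^x .
  \]
  \begin{enumerate}
  \item The sets $\beta(J_j^{\Delta})$ form an $n$-filtration of
    $(P^{\Delta},\chi)$.
  \item If $x \in P_j$ is fixed by a subgroup $\Delta' \subset \Delta$
    of index $b$, then for this filtration
    \[
      \sum_{\delta \in \Delta/\Delta'} \delta x \in (P^{\Delta})_{bj} .
    \]
    In particular, $P_j \cap P^{\Delta} \subset (P^{\Delta})_j$.
  \end{enumerate}
\end{lem}

\begin{proof}
  We use repeatedly that the sum of a $\Delta$-invariant
  $\F_p$-valued function with finite support on a $\Delta$-set equals
  its sum over the fixed points. Applied to $P$, this gives
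  $\chi \circ \beta = \chi$. Applied to the set of pairs $(x,y)$ with
  $x+y = z$, for $z \in P^{\Delta}$, it shows that $\beta$ is a ring
  homomorphism. As $\beta$ is the identity on $\F_p[P^{\Delta}]$, it is
  surjective and (1) follows.

  For (2), consider the element
  \[
    \theta = \prod_{\delta \in \Delta/\Delta'} (e^{\delta x} - 1) =
    \sum_{S \subset \Delta/\Delta'} (-1)^{b-|S|} e^{\sum_{\delta \in S}
      \delta x}
  \]
  of $J_{bj}^{\Delta}$. The only subsets $S$ fixed by $\Delta$ are the
  empty set and the whole set, so
  $\beta(\theta) = e^{\sum \delta x} + (-1)^b$. Since $b$ is a power of
  $p$, we have $(-1)^b = -1$ in $\F_p$.
\end{proof}

\subsection{A vanishing criterion}

The Euler characteristics that we need to add up will be those of round
downs of $\Q$-divisors, and the following proposition handles such
sums. Its proof is in the spirit of the Chevalley--Warning theorem and
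of Olson's use of group algebras in \cite{olson}.

\begin{prop} \label{p:vanish}
  Suppose $(P,\chi)$ is given an $n$-filtration. Let
  $b_1,\dots,b_s$ and $q_1,\dots,q_r$ be nonnegative powers of $p$, and
  let $\lambda_1,\dots,\lambda_r \in p^{\Z}$. Let
  \[
    x_{\alpha} \in P_{b_{\alpha}}, \qquad a_{i\alpha} \in
    \frac{\lambda_i}{b_{\alpha}}\Z \qquad (1 \leq i \leq r,\ 1 \leq
    \alpha \leq s).
  \]
  If $\sum_i \lambda_i(q_i - 1) > n$, then
  \[
    \sum_{c} \chi\Big( \sum_{\alpha} \Big\lf \sum_i c_i a_{i\alpha}
    \Big\rf x_{\alpha} \Big) = 0 ,
  \]
  where $c = (c_1,\dots,c_r)$ runs over the integer vectors with
  $0 \leq c_i < q_i$.
\end{prop}

\begin{proof}
  Put $\tau_{\alpha} = e^{x_{\alpha}} - 1 \in J_{b_{\alpha}}$. Modulo
  $J_{n+1}$ this element is nilpotent, and
  $e^{mx_{\alpha}} = \sum_j \binom{m}{j} \tau_{\alpha}^j$ for all
  $m \in \Z$. The product $\prod_{\alpha} \tau_{\alpha}^{j_{\alpha}}$
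  lies in $J_{n+1}$ if $\sum b_{\alpha}j_{\alpha} > n$. It is therefore
  enough to show that
  \[
    T = \sum_c \prod_{\alpha} \binom{\lf \sum_i c_i a_{i\alpha}
      \rf}{j_{\alpha}}
  \]
  is zero in $\F_p$ whenever $\sum b_{\alpha}j_{\alpha} \leq n$.

  Let $Q \geq 1$ be a power of $p$ such that all the numbers
  $Q\lambda_i/b_{\alpha}$ are integers. For $m \in \Z$ we have
  $(1+t)^m = (1+t^Q)^{\lf m/Q \rf}(1+t)^{m'}$ in $\F_p[[t]]$, with
  $0 \leq m' < Q$, so the coefficient of $t^{Qj}$ in $(1+t)^m$ is
  $\binom{\lf m/Q \rf}{j}$. Define $u_i \in \F_p[[t_1,\dots,t_s]]$ by
  \[
    1 + u_i = \prod_{\alpha} (1+t_{\alpha})^{Qa_{i\alpha}} .
  \]
  Then $T$ is the coefficient of
  $\prod_{\alpha} t_{\alpha}^{Qj_{\alpha}}$ in
  \[
    \sum_c \prod_i (1+u_i)^{c_i} = \prod_i u_i^{q_i - 1} .
  \]
  Give $t_{\alpha}$ the degree $b_{\alpha}/Q$. The series
  $(1+t_{\alpha})^{Qa_{i\alpha}}$ is an integral power of
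  $1 + t_{\alpha}^{Q\lambda_i/b_{\alpha}}$, so every monomial in $u_i$
  has degree at least $\lambda_i$. Hence every monomial in
  $\prod_i u_i^{q_i-1}$ has degree greater than $n$. The monomial
  $\prod_{\alpha} t_{\alpha}^{Qj_{\alpha}}$ has degree
  $\sum b_{\alpha}j_{\alpha} \leq n$, so $T = 0$.
\end{proof}

\section{Eigensheaves of abelian covers} \label{s:eigen}

In this section $k$ satisfies (I) or (II), $X$ is a smooth projective
variety of dimension $n$ over $k$, and $G \subset \Bir(X)$ is a finite
abelian $p$-group. We express $\chi(X,\cO_X)$ in terms of line bundles
on a model of $X/G$ and then locate these line bundles in the
filtrations of \S\ref{s:euler}.

\subsection{Reduction to rational characters} \label{s:setup}

By resolution of singularities, there is a smooth projective variety
$Y$ with function field $k(X)^G$ such that the normalisation
$\pi: Z \to Y$ of $Y$ in $k(X)$ is \'etale outside a simple normal
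crossings divisor. By Abhyankar's lemma $Z$ has quotient singularities.
These are rational, so $\chi(Z,\cO_Z) = \chi(X,\cO_X)$.

Let $\ell \geq 4$ be a power of $p$ which kills $G$. Set
$k' = k(\zeta_{\ell})$, $\Gamma = \Gal(k'/k)$ and
$\wh{G} = \Hom(G,k'^{\times})$. The group $\Gamma$ is an abelian
$p$-group, and its action on $k'(X)$ commutes with that of $G$. For
$\psi \in \wh{G}$, a \emph{$\psi$-eigenfunction} is a nonzero element
of $k'(X)$ on which $G$ acts by $\psi$. By Hilbert's Theorem 90 there is
one defined over any subextension of $k'/k$ containing the values of
$\psi$, and it is unique up to $k'(Y)^{\times}$. If $f$ is a
$\psi$-eigenfunction and $\sigma \in \Gamma$ raises $\zeta_{\ell}$ to
the power $u$, then $\sigma f$ is a $\psi^u$-eigenfunction.

To an eigenfunction $f$ we attach the $\Q$-divisor
$(f) = \ell^{-1}\dv(f^{\ell})$ on $Y_{k'}$. Here and below we identify
divisors over subextensions of $k'/k$ with their pullbacks to $Y_{k'}$;
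as the base change is \'etale, this does not alter coefficients. Let
\[
  L_{\psi} \in P := \Pic(Y_{k'})
\]
be the class of $\lf (f) \rf$, for any $\psi$-eigenfunction $f$. The map
$\psi \mapsto L_{\psi}$ is $\Gamma$-equivariant. Let
$\chi: P \to \F_p$ be the Euler characteristic modulo $p$, which is
$\Gamma$-invariant.

\begin{lem} \label{l:sum}
  The image of $\chi(X,\cO_X)$ in $\F_p$ is
  $\sum_{\psi \in \wh{G}^{\Gamma}} \chi(L_{\psi})$.
\end{lem}

\begin{proof}
  Let $f$ be a $\psi$-eigenfunction and $h \in k'(Y)^{\times}$. As
  $Z_{k'}$ is normal, $hf$ is regular above an open set
  $U \subset Y_{k'}$ if and only if $(hf)^{\ell}$ is regular on $U$,
  that is, $\dv(h) + \lf (f) \rf \geq 0$ on $U$. So the
  $\psi$-eigensheaf of $\pi_*\cO_{Z_{k'}}$ is a line bundle with class
  $L_{\psi}$, as is standard (compare \cite[\S3]{ev}). Hence
  $\chi(X,\cO_X)$ reduces to $\sum_{\psi \in \wh{G}} \chi(L_{\psi})$,
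  and the nontrivial $\Gamma$-orbits contribute zero to this sum.
\end{proof}

Let $k_0 = k$ in case (I) and $k_0 = k(\zeta_4)$ in case (II), so that
$k_0$ always satisfies (I), and let $\Gamma_0 = \Gal(k'/k_0)$. We give
$P$ the $n$-filtration of Example \ref{e:snapper}. Lemma \ref{l:brauer}
with $\Delta = \Gamma_0$ then gives an $n$-filtration of
$(P^{\Gamma_0},\chi)$. This is preserved by $\Gamma/\Gamma_0$, so in
case (II) we may apply the lemma again, with
$\Delta = \Gamma/\Gamma_0$, to get an $n$-filtration of
$(P^{\Gamma},\chi)$. The subgroups $(P^{\Gamma_0})_j$ and
$(P^{\Gamma})_j$ will always refer to these filtrations, and we will say
that a divisor lies in one of them if its class does.

\subsection{Norms of eigenfunctions} \label{s:norm}

Let $\psi \in \wh{G}$ have order $d > 1$. In this subsection we write
\[
  k_1 = k_0(\zeta_d), \qquad w = w_{k_0}(d), \qquad q = q_{k_0}(d).
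\]
Choose a $\psi$-eigenfunction $f \in k_1(X)$ and let $g \in k_0(X)$ be
its norm. For a prime divisor $D$ on $Y_{k_0}$, let $b_D$ be the number
of irreducible components of $D_{k_1}$. They are permuted transitively
by $\Gal(k_1/k_0)$, so $b_D$ divides $w$. Let $m_D$ be $q$ times the sum
of the coefficients of $(f)$ along these components.

\begin{lem} \label{l:norm} $ $
  \begin{enumerate}
  \item $g$ is an eigenfunction for a generator of the group
    $\langle \psi^w \rangle$, which has order $q$.
  \item The numbers $m_D$ are integers and
    $(g) = \sum_D \frac{w}{q\, b_D}\, m_D\, D$.
  \item $D \in (P^{\Gamma_0})_{b_D}$.
  \end{enumerate}
\end{lem}

\begin{proof}
  By \eqref{e:gal}, $g$ is an eigenfunction for the power of $\psi$
  with exponent
  \[
    \sum_{t=0}^{w-1} (1+qt) = w\Big(1 + \frac{q(w-1)}{2}\Big) .
  \]
  The integer $q(w-1)/2$ is divisible by $p$: if $p$ is odd then $w$ is
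  odd and $p \mid q$, and if $p = 2$ and $w > 1$ then $4 \mid q$. This
  proves (1).

  By \eqref{e:gal} again, there is $\sigma \in \Gal(k_1/k_0)$ with
  $\sigma\zeta_d = \zeta_d^{1+q}$. The function $f^{1+q}/\sigma f$ is
  $G$-invariant, so it lies in $k_1(Y)$. Since $\sigma$ permutes the
  components of $D_{k_1}$, the sum of the orders of this function along
  them is $(1+q)m_D/q - m_D/q = m_D$. Thus $m_D \in \Z$. The divisor
  $(g)$ is the sum of the $w$ conjugates of $(f)$, so its coefficient
  along any component of $D_{k_1}$ is $(w/b_D)(m_D/q)$. This proves
  (2).

  Finally, $D_{k'}$ is the sum of a $\Gamma_0$-orbit of at least $b_D$
  prime divisors, so (3) follows from Lemma \ref{l:brauer}(2) with
  $j=1$.
\end{proof}

\subsection{Quadratic characters in the real case} \label{s:real}

We now assume (II) and let $\iota \in \Gamma$ be the element inverting
$\zeta_{\ell}$. It generates $\Gamma/\Gamma_0$. If $\psi$ has order
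$d \geq 4$, the norm from $k(\zeta_d)$ to $k$ of a $\psi$-eigenfunction
is $G$-invariant, so Lemma \ref{l:norm} has no direct analogue over
$k$. Instead we take the norm to $k_0$, and then examine the action of
$\iota$ on its divisor.

Let $\ve \in \wh{G}$ have order $2$, so $L_{\ve} \in P^{\Gamma}$. For an
$\ve$-eigenfunction $h$ we may write
\[
  (h) = \lf (h) \rf + \tfrac{1}{2} B_{\ve}
\]
with $B_{\ve}$ a reduced divisor. It does not depend on $h$, so it is
$\Gamma$-invariant and we view it as a divisor on $Y$.

\begin{lem} \label{l:real}
  Let $\psi \in \wh{G}$ have order $d \geq 4$, let $\ve = \psi^{d/2}$
  and let $w = w_k(d)/2$.
  \begin{enumerate}
  \item Every prime divisor of $Y$ contained in $B_{\ve}$ lies in
    $(P^{\Gamma})_{2w}$.
  \item $L_{\ve} \in (P^{\Gamma})_w$.
  \end{enumerate}
\end{lem}

\begin{proof}
  We use the notation of \S\ref{s:norm}, noting that $w = w_{k_0}(d)$
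  and $4 \mid q$. By Lemma \ref{l:norm}, $h = g^{q/2}$ is an
  $\ve$-eigenfunction and
  \begin{equation} \label{e:h}
    (h) = \sum_D \frac{w}{2b_D}\, m_D\, D ,
  \end{equation}
  the sum being over the prime divisors of $Y_{k_0}$. The function
  $f \cdot \iota f$ is $G$-invariant, and the sum of its orders along
  the components of $D_{k_1}$ is $(m_D + m_{\iota D})/q$. Therefore
  \[
    m_D + m_{\iota D} \equiv 0 \pmod 4 .
  \]
  It follows that the finite set $\Sigma$ of all $D$ with $m_D$ odd is
  preserved by $\iota$, and that $\iota$ fixes no element of it. Since
  $b_{\iota D} = b_D$, the subsets
  \[
    \Sigma_1 = \{D \in \Sigma : b_D = w\}, \qquad \Sigma_2 = \{D \in
    \Sigma : b_D < w\}
  \]
  are also preserved by $\iota$.

  By \eqref{e:h}, $B_{\ve}$ is the sum of the elements of
  $\Sigma_1$. Its components over $k$ are thus the divisors
  $D + \iota D$ with $D \in \Sigma_1$. Such a $D$ lies in
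  $(P^{\Gamma_0})_w$ by Lemma \ref{l:norm}(3), so (1) follows from Lemma
  \ref{l:brauer}(2).

  To prove (2), choose a set $R$ of representatives for the
  $\iota$-orbits in $\Sigma_2$. Then \eqref{e:h} gives
  $\lf (h) \rf = M + A + \iota A$, where
  \[
    M = \sum_D \frac{w}{b_D} \Big\lf \frac{m_D}{2} \Big\rf D, \qquad A =
    \sum_{D \in R} \frac{w}{2b_D}\, D .
  \]
  If $w = 1$ then $A = 0$. Otherwise $A \in (P^{\Gamma_0})_{w/2}$ by
  Lemma \ref{l:norm}(3) and \eqref{e:p}. In both cases, Lemma
  \ref{l:brauer}(2) shows that $A + \iota A \in (P^{\Gamma})_w$. Lemma
  \ref{l:norm}(3) and \eqref{e:p} also give
  $M \in (P^{\Gamma_0})_w$. The divisor $M$ need not be fixed by
  $\iota$, but its class is, because this is true of $L_{\ve}$ and of
  $A + \iota A$. So $M \in (P^{\Gamma})_w$ by the last statement of
  Lemma \ref{l:brauer}, and (2) follows.
\end{proof}

\section{Abelian \texorpdfstring{$p$}{p}-groups acting on rationally
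  connected varieties} \label{s:main}

We can now prove the lower bound on the dimension. Rational
connectedness plays no role in it.

\begin{thm} \label{t:main}
  Let $k$ satisfy {\rm (I)} or {\rm (II)} and let $X$ be a smooth
  projective variety over $k$ with $\chi(X,\cO_X)$ prime to $p$. Then
  $c_k(G) \leq \dim(X)$ for every finite abelian $p$-subgroup $G$ of
  $\Bir(X)$.
\end{thm}

\begin{proof}
  We use the notation of \S\ref{s:setup} and suppose that
  $c_k(G) > n = \dim(X)$. By Lemma \ref{l:sum}, we will have a
  contradiction once we show that
  \begin{equation} \label{e:goal}
    \sum_{\psi \in \wh{G}^{\Gamma}} \chi(L_{\psi}) = 0 .
  \end{equation}
  Write $\wh{G} = \prod_{i=1}^r \langle \psi_i \rangle$ with $\psi_i$ of
  order $d_i > 1$. Put $q_i = q_k(d_i)$ and $\lambda_i =
  w_k(d_i)/q_i$. Then $\lambda_i \in p^{\Z}$,
  \[
    \sum_i \lambda_i(q_i - 1) = c_k(G) > n ,
  \]
  and $\wh{G}^{\Gamma} = \Hom(G,k^{\times})$ is the product of the
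  subgroups of order $q_i$ of the groups $\langle \psi_i \rangle$. We
  will apply Proposition \ref{p:vanish} to $(P^{\Gamma},\chi)$ with
  these $q_i$ and $\lambda_i$.

  Suppose (I) holds. Lemma \ref{l:norm} for $\psi_i$ gives an
  eigenfunction $g_i \in k(X)$ and, for each prime divisor $D$ of $Y$, a
  power $b_{iD}$ of $p$. Let $b_D = \max_i b_{iD}$. Then
  $D \in (P^{\Gamma})_{b_D}$, and the coefficient $a_{iD}$ of $(g_i)$
  along $D$ lies in $(\lambda_i/b_{iD})\Z \subset
  (\lambda_i/b_D)\Z$. The products $\prod_i g_i^{c_i}$ with
  $0 \leq c_i < q_i$ provide exactly one eigenfunction for each
  $\psi \in \wh{G}^{\Gamma}$, and the corresponding $L_{\psi}$ is the
  class of
  \[
    \sum_D \Big\lf \sum_i c_i a_{iD} \Big\rf D .
  \]
  So \eqref{e:goal} follows from Proposition \ref{p:vanish}, with the
  $x_{\alpha}$ being the classes of the prime divisors occurring in some
  $(g_i)$.

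  Now suppose (II) holds, so $q_i = 2$ and $\lambda_i =
  w_k(d_i)/2$. Let $\ve_i = \psi_i^{d_i/2}$. Multiplying eigenfunctions,
  we see that for $\psi = \prod_i \ve_i^{c_i}$ with $c_i \in \{0,1\}$,
  \[
    L_{\psi} = \sum_j c_j L_{\ve_j} + \Big\lf \frac{1}{2}\sum_i c_i
    B_{\ve_i} \Big\rf .
  \]
  This has the form required in Proposition \ref{p:vanish}, with
  elements $x_{\alpha}$ of the following two kinds.
  \begin{itemize}
  \item $x_{\alpha} = L_{\ve_j}$ and $b_{\alpha} =
    \max(\lambda_j,1)$. Here $a_{i\alpha}$ is $1$ if $i = j$ and $0$
    otherwise.
  \item $x_{\alpha}$ is the class of a prime divisor $D$ of $Y$
    contained in some $B_{\ve_i}$, and
    $b_{\alpha} = \max\{2\lambda_i : D \subset B_{\ve_i}\}$. Here
    $a_{i\alpha}$ is $1/2$ if $D \subset B_{\ve_i}$ and $0$ otherwise.
  \end{itemize}
  In both cases $a_{i\alpha} \in (\lambda_i/b_{\alpha})\Z$. The
  condition $x_{\alpha} \in (P^{\Gamma})_{b_{\alpha}}$ is automatic if
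  $b_{\alpha} = 1$. If $b_{\alpha} > 1$, then it is determined by an
  index $i$ with $d_i \geq 4$, and the condition holds by Lemma
  \ref{l:real}. Thus \eqref{e:goal} holds in this case too.
\end{proof}

To show that the bound is attained we use diagonal
hypersurfaces. Examples of this kind are well known over $\C$; compare
\cite[\S3]{kz} and \cite[Proposition 1.7]{loginov}.

\begin{lem} \label{l:diagonal}
  Let $a_1,\dots,a_l > 1$ be powers of $p$ with $\sum_j 1/a_j = 1$. Then
  the hypersurface $H \subset \A^l$ given by
  $y_1^{a_1} + \dots + y_l^{a_l} = 1$ is rationally connected.
\end{lem}

\begin{proof}
  We may assume that $k$ is algebraically closed. We have $l \geq 2$,
  and $H$ is irreducible by Eisenstein's criterion. Setting
  $z_j/z_0 = y_j^{a_j}$ maps $H$ to the hyperplane
  $\bP^{l-1} = \{z_1 + \dots + z_l = z_0\}$ in $\bP^l$. Let $V$ be the
  normalisation of this hyperplane in $k(H)$. It is a Kummer cover
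  branched along the simple normal crossings divisor
  $z_0z_1\cdots z_l = 0$, with ramification index $a_j$ along
  $z_j = 0$, where $a_0 = \max_{j \geq 1} a_j$. So $V$ has quotient
  singularities, and $K_V$ is the pullback of a $\Q$-divisor of degree
  \[
    -l + \sum_{j=0}^l \Big(1 - \frac{1}{a_j}\Big) = -\frac{1}{a_0} .
  \]
  A projective variety with klt singularities and ample anticanonical
  divisor is rationally connected by \cite{zhang}.
\end{proof}

\begin{thm} \label{t:converse}
  Let $k$ satisfy {\rm (I)} or {\rm (II)}, let $G$ be a finite abelian
  $p$-group and let $n \geq 1$. Then $G$ acts faithfully on a rationally
  connected variety of dimension $n$ over $k$ if and only if
  $c_k(G) \leq n$. In case {\rm (II)}, and in case {\rm (I)} when
  $p = 3$ and $\zeta_9 \notin k$, this holds if and only if $G$ embeds
  in $\Cr_n(k)$.
\end{thm}

\begin{proof}
  A smooth projective rationally connected variety has
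  $\chi(X,\cO_X) = 1$, so the inequality is necessary by Theorem
  \ref{t:main}. For the converse, we may multiply by an affine space, so
  it suffices to construct a variety of dimension
  $\lceil c_k(G) \rceil$ which is rationally connected, and rational in
  the cases listed. Write $G = \prod_i \Z/d_i\Z$, $w_i = w_k(d_i)$ and
  $q_i = q_k(d_i)$.

  Suppose (II) holds. For $d = d_i \geq 4$ let
  $t = 2 + \zeta_d + \zeta_d^{-1}$, so $[k(t):k] = w_i/2$. A
  $2 \times 2$ matrix with trace and determinant both equal to $t$ has
  eigenvalues $1 + \zeta_d$ and $1 + \zeta_d^{-1}$. Their ratio is
  $\zeta_d$, so we get an element of order $d$ in $\PGL_2(k(t))$. Hence
  $\Z/d\Z$ acts faithfully on the Weil restriction of $\bP^1$ from
  $k(t)$ to $k$, which is a rational variety of dimension $w_i/2$. The
  factors of order $2$ each contribute $1/2$ to $c_k(G)$, and we let
  them act two at a time on copies of $\bP^1$, by
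  $x \mapsto \pm x^{\pm 1}$, using one more copy if a factor is left
  over. The product of all these varieties is as required.

  Suppose (I) holds. Let $G$ act on the affine space with coordinates
  $y_{ij}$, $0 \leq j < w_i$, the generator of the $i$-th factor acting
  by
  \[
    y_{i,0} \mapsto y_{i,1} \mapsto \cdots \mapsto y_{i,w_i-1} \mapsto
    \zeta_{q_i}\, y_{i,0}
  \]
  and fixing the other coordinates. This transformation is defined over
  $k$, has order $w_iq_i = d_i$, and permutes the functions
  $y_{ij}^{q_i}$ cyclically.

  Give the index $(i,j)$ the mass $1/q_i$, and let
  $m = \lf \sum_i w_i/q_i \rf$. We claim that there are $m$ disjoint sets
  of indices, each of mass $1$, which are permuted by $G$. If
  $w_i \geq q_i$, we divide the indices $(i,j)$ into $w_i/q_i$ such sets
  according to the class of $j$ modulo $w_i/q_i$. For each remaining $i$
  we keep the indices $(i,j)$ together in a block, whose mass $w_i/q_i$
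  is a negative power of $p$. List the blocks in order of decreasing
  mass. Each partial sum of the masses is a multiple of the next mass,
  so the partial sums do not skip any integer. Grouping consecutive
  blocks proves the claim.

  Let $X$ be defined by the $m$ equations
  $\sum_{(i,j) \in S} y_{ij}^{q_i} = 1$, one for each of these sets
  $S$. It is preserved by $G$ and has dimension
  $\sum_i w_i - m = \lceil c_k(G) \rceil$. It is a product of an affine
  space and hypersurfaces as in Lemma \ref{l:diagonal}, so it is
  rationally connected. The elements of order $p$ in $G$ act by
  nontrivial diagonal matrices and no coordinate vanishes identically on
  $X$, so the action is faithful. Finally, if $p = 3$ and
  $\zeta_9 \notin k$ then all $q_i$ are equal to $3$, and each
  hypersurface is an open subset of the Fermat cubic surface. This
  surface contains two skew lines defined over $k$, so it is rational.
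\end{proof}

\begin{rem} \label{r:other} $ $
  \begin{enumerate}
  \item Under the stronger assumption that $X$ has a Chern number prime
    to $p$, and for biregular actions, Haution \cite{haution-ed} proves
    that $\sum_i [k(\zeta_{d_i}):k(\zeta_p)] \leq \dim(X)$. Theorem
    \ref{t:converse} shows that the factors $1 - 1/q_k(d_i)$ are
    unavoidable for rationally connected varieties.
  \item For $k = \C$, the number $c_k(G)$ is the invariant
    $\sum_i (1 - 1/d_i)$ of Loginov \cite{loginov}, who shows that it
    governs the actions of all finite abelian groups on rationally
    connected varieties of dimension at most three, and asks whether it
    does so in every dimension \cite[Question 1.8]{loginov}. For
    $p$-groups this is the case of Theorem \ref{t:main} in which the
    Galois group is trivial. Our congruences do not combine different
    primes.
  \item Theorem \ref{t:converse} does not hold as stated for all
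    fields. If $k = \Q(\sqrt{-2})$ then $c_k(\Z/8\Z) = 1$, but no smooth
    conic over $k$ has an automorphism of order $8$ since
    $\zeta_8 + \zeta_8^{-1} \notin k$. Over any field one gets a
    necessary condition by applying Theorem \ref{t:main} after adjoining
    $\zeta_p$, or $\zeta_4$ if $p=2$.
  \end{enumerate}
\end{rem}

\section{Cremona groups} \label{s:cremona}

We now make the criterion explicit for the fields considered in the
introduction.

\begin{cor} \label{c:cyclo}
  Let $k = \Q(\zeta_p)$ and let $d_1,\dots,d_r > 1$ be powers of
  $p$. The group $G = \prod_i \Z/d_i\Z$ acts faithfully on a rationally
  connected variety of dimension $n \geq 1$ over $k$ if and only if
  \[
    \sum_i \frac{d_i}{p} \leq \frac{pn}{p-1} .
  \]
  For $p \leq 3$, this holds if and only if $G$ embeds in $\Cr_n(k)$.
\end{cor}

\begin{proof}
  The field $k$ satisfies (I) if $p$ is odd and (II) if $p=2$. In both
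  cases $w_k(d_i) = d_i/p$ and $q_k(d_i) = p$, so this is a special case
  of Theorem \ref{t:converse}.
\end{proof}

Taking $p = 2$ gives Theorem \ref{t:Q}. Since $\sum_i d_i/p$ is an
integer, we also get Theorem \ref{t:p}(1).

\begin{ex}
  Let $G$ be an abelian $2$-group with $a$ cyclic factors of order $2$
  and $b$ of larger order. Then $c_{\R}(G) = a/2 + b$, so $G$ embeds in
  $\Cr_n(\R)$ if and only if $a + 2b \leq 2n$.
\end{ex}

Quotients of rationally connected varieties are rationally connected, so
our bound applies to all abelian subquotients of a finite group of
birational automorphisms. This gives an estimate for arbitrary
$p$-groups.

\begin{cor} \label{c:minkowski}
  Let $X$ be a rationally connected variety of dimension $n \geq 1$ over
  $\Q$ or $\Q(\zeta_p)$, and let $N = \lf pn/(p-1) \rf$. If $\Bir(X)$
  has a subgroup $G$ of order $p^v$, then $v \leq 2N\log_2(2N)$.
\end{cor}

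\begin{proof}
  We may assume that the base field is $k = \Q(\zeta_p)$ and that
  $v > 0$. Let $G = G^{(0)} \supset \cdots \supset G^{(m)} = 1$ be the
  derived series, with $G^{(m-1)} \neq 1$. The group $G^{(j)}/G^{(j+1)}$
  acts faithfully on the fixed field of $G^{(j+1)}$ in $k(X)$, which is
  the function field of a rationally connected variety of dimension
  $n$. If its cyclic factors have orders $p^{s_i}$, Theorem \ref{t:main}
  gives $\sum s_i \leq \sum p^{s_i-1} \leq N$, as in Corollary
  \ref{c:cyclo}. So $v \leq mN$.

  On the other hand, $G^{(m-1)}$ is contained in the $2^{m-1}$-th term of
  the lower central series of $G$, so $v \geq 2^{m-1}$. Thus
  $v/(1 + \log_2 v) \leq N$. The function $x/(1 + \log_2 x)$ is strictly
  increasing for $x \geq 2$. Put $L = \log_2(2N)$. Since $L = 1$ or
  $L \geq 2$, we have $1 + \log_2 L \leq L$, so the value of this
  function at $x = 2NL$ is at least $N$. Hence $v \leq 2NL$.
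\end{proof}

\begin{rem} \label{r:end} $ $
  \begin{enumerate}
  \item For $p=2$, Corollary \ref{c:minkowski} gives
    $v \leq 4n\log_2(4n)$. The dihedral group of order $8$ acts on
    $\bP^1_{\Q}$, so $(\bP^1_{\Q})^n$ has a $2$-group of automorphisms
    with $v = 3n + v_2(n!)$, where $v_2$ is the $2$-adic valuation. This
    is the maximum for $\Cr_n(\Q)$ when $n \leq 2$
    \cite{serre-cremona}, and we do not know whether it is so for all
    $n$.
  \item For odd $p$, Corollary \ref{c:cyclo} gives only a necessary
    condition for an abelian $p$-group to embed in $\Cr_n(\Q)$. Our
    method does not detect extensions of the base field of degree prime
    to $p$. In particular, it gives no bound on the primes which occur as
    orders of elements of $\Cr_n(\Q)$.
  \end{enumerate}
\end{rem}

\end{document}
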